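\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\B}{\mathbb B}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\EE}{\mathcal E}
\newcommand{\id}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Sharp asymptotics of the fluctuations\\
for internal diffusion limited aggregation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The internal DLA cluster of radius $n$ in $\Z^d$ is known to differ from
a ball by $O(\log n)$ when $d=2$, and by $O(\sqrt{\log n})$ when $d\ge3$.
We find the exact first order of the inner and outer errors in every
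dimension $d\ge2$. In the plane, where the order of magnitude was open,
both errors are equivalent in probability to $\log(n)/\sqrt\pi$. For
$d\ge3$ we locate the inner error up to an additive constant, and we show
that the outer error has a strictly larger leading constant, given by a
variational formula. We also identify the almost sure lower and upper
limits. The proofs rest on an exact representation of internal DLA as a
deterministic flow that fills sites with independent exponential
capacities.
\end{abstract}

\section{Introduction}

Let $S_1,S_2,\dots$ be independent simple random walks on $\Z^d$, $d\ge2$,
issued from the origin. Internal diffusion limited aggregation (internal
DLA) is the sequence of clusters defined by $A(0)=\emptyset$ and
\[
A(N)=A(N-1)\cup\{\text{first site of $S_N$ outside }A(N-1)\}.
\]
Write $\|\cdot\|$ for the euclidean norm,
$\B(x,r)=\{y\in\Z^d:\|y-x\|<r\}$ and $\B_r=\B(0,r)$. For an integer $n$,
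the inner and outer errors are given by
\begin{equation}\label{errors}
n-\delta_I(n)=\min_{z\notin A(|\B_n|)}\|z\|,\qquad
n+\delta_O(n)=\max_{z\in A(|\B_n|)}\|z\|.
\end{equation}

The model goes back to Meakin and Deutch \cite{MD} and to Diaconis and
Fulton \cite{DF}. Lawler, Bramson and Griffeath \cite{LBG} proved that both
errors are $o(n)$. Up to logarithmic factors, Lawler \cite{L95} bounded
them by $n^{1/3}$, and Asselah and Gaudilli\`ere \cite{AG0} by
$n^{1/(d+1)}$ when $d\ge3$. The best upper bounds were then found
independently by Asselah and Gaudilli\`ere \cite{AG1,AG2} and by Jerison,
Levine and Sheffield \cite{JLS1,JLS2}. Throughout the paper,
\[
\ell=\ell(n)=\log n\quad\text{if }d=2,\qquad
\ell=\ell(n)=\sqrt{\log n}\quad\text{if }d\ge3.
\]

\begin{theorem}[\cite{AG2,JLS1,JLS2}]\label{th-known}
For $d\ge2$ there is a constant $C$ such that, almost surely,
$\delta_I(n)\le C\ell(n)$ and $\delta_O(n)\le C\ell(n)$ for all large $n$.
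\end{theorem}

Lower bounds are the subject of \cite{AG3}. It is shown there that errors
of order $\sqrt{\log n}$ occur infinitely often, so that
Theorem~\ref{th-known} has the right order when $d\ge3$. For $d=2$, that
paper outlines an improvement to $\sqrt{\log n\log\log n}$, and conjectures
that both errors exceed a multiple of $\log n$ infinitely often. The
sharpness of the planar bound is still listed as open in \cite{BSY}.

We prove this conjecture, and we compute the constants in all dimensions.
One of them needs a definition. A \emph{bridge} is a pair $(D,x)$, where
$D\subset\Z^d$ is a finite set containing $0$, and $x\notin D$ is a site
at which a walk from $0$ can exit $D$. Its \emph{volume}, its \emph{cost},
and its \emph{height} along a unit vector $\theta$ are
\[
m=|D|,\qquad \kappa=-\log\P_0(\text{the walk exits $D$ at $x$})>0,
\qquad \rho=x\cdot\theta .
\]
For $\lambda>0$ we set
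\begin{equation}\label{def-I}
f_\theta(\lambda)=\inf_{\text{bridges with }\rho>0}
\frac{\lambda m+\kappa}{\rho},\qquad\text{and}\qquad
I_d=\sup_{\|\theta\|=1}\int_0^\infty\frac{d\lambda}{f_\theta(\lambda)^2}.
\end{equation}
For $d\ge3$, let $g\in(1,2)$ be the expected number of visits of the walk
to its starting point, time $0$ included.

\begin{theorem}\label{th-main}
Define
\[
\beta_I=\beta_O=\frac1{\sqrt\pi}\quad\text{if }d=2,\qquad\qquad
\beta_I=\sqrt{\frac gd},\quad\beta_O=\sqrt{2I_d}\quad\text{if }d\ge3 .
\]
These constants are positive and finite. For $(\delta,\beta)$ equal to
$(\delta_I,\beta_I)$ or to $(\delta_O,\beta_O)$,
\[
\frac{\delta(n)}{\ell(n)}\longrightarrow\beta\sqrt{d-1}
\quad\text{in probability},
\]
and almost surely
\[
\liminf_{n\to\infty}\frac{\delta(n)}{\ell(n)}=\beta\sqrt{d-1},\qquad
\limsup_{n\to\infty}\frac{\delta(n)}{\ell(n)}=\beta\sqrt d .
\]
\end{theorem}

For the inner error in the transient case we can be more precise.

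\begin{theorem}\label{th-inner}
For $d\ge3$ there is a constant $C$ such that
\[
\lim_{n\to\infty}P\Big(\Big|\delta_I(n)-
\sqrt{\tfrac{d-1}{d}\,g\log n}\,\Big|\le C\Big)=1 .
\]
Moreover, almost surely, both
$\liminf_n\big(\delta_I(n)-\sqrt{\frac{d-1}d g\log n}\,\big)$ and
$\limsup_n\big(\delta_I(n)-\sqrt{g\log n}\,\big)$ lie in $[-C,C]$.
\end{theorem}

In the plane, the outradius and the inradius of a cluster of $N=|\B_n|$
sites thus typically differ by $(1+o(1))\pi^{-1/2}\log N$, where
$\pi^{-1/2}\approx0.564$. The simulations of Friedrich and Levine
\cite{FL} were fitted by $0.528\log N-0.457$. For $d\ge3$, the bridge
$(\{0\},e_1)$ gives $I_d\ge1/\log(2d)$. Hence
$\beta_O^2>2/d>\beta_I^2$: the longest tentacle is longer than the deepest
hole is deep.

Let us describe the method. Give each site $x$ an independent exponential
capacity $\eta_x$. Pour a fluid at the origin, and let it spread according
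to the exit distribution from the set of full sites. We call this the
\emph{filling process}. Its full sites form exactly an internal DLA cluster
in Poisson time. On the other hand, it is a version with random capacities
of the divisible sandpile of Levine and Peres \cite{LP}. Its odometer
therefore solves a discrete free boundary problem with independent
coefficients, and this reveals three mechanisms.
\begin{itemize}
\item For $d=2$, the whole boundary follows, up to $o(\log n)$, an explicit
linear function of the capacities. The errors are the extremes of this
log-correlated field.
\item For $d\ge3$, a hole at depth $L$ is due to a single site of capacity
about $dL^2/g$.
\item For $d\ge3$, a tentacle of length $L$ is a chain of bridges with very
small capacities. The best chain has probability about
$\exp(-L^2/(2I_d))$.
\end{itemize}
The factors $\sqrt{d-1}$ and $\sqrt d$ reflect the numbers of sites on a
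sphere and in a ball.

Several ingredients are borrowed. Poisson time is used in \cite{JLS3,AG3},
and building a growth process from exponential thresholds is a classical
device, familiar from the Eden model. We do not know of an earlier use of
it for internal DLA. The comparison function $q_r$ below comes from
\cite{LP}. Random walk representations of the odometer of sandpiles with
random masses are developed in \cite{BPS}. Testing the cluster against a
Poisson kernel is the idea of \cite{JLS1}, and a log-correlated limit for
\emph{averaged} fluctuations is proved in \cite{JLS3}. Our
Proposition~\ref{prop-tentacle} plays the role of the thin tentacle
estimate, Lemma~A of \cite{JLS1}, and tapered tentacles appear in
\cite{AG3} for $d=2$. The only result on internal DLA that we assume is
Theorem~\ref{th-known}.

We leave two questions open.
\begin{itemize}
\item Is $\delta(n)-\pi^{-1/2}(\log n-\frac34\log\log n)$ tight when $d=2$?
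\item Is the supremum in \eqref{def-I} attained at a coordinate direction?
\end{itemize}

Section~\ref{sec-tools} collects notation and standard estimates.
Section~\ref{sec-filling} constructs the filling process and couples it
with internal DLA. Section~\ref{sec-odometer} estimates its odometer, and
Section~\ref{sec-tentacles} the cost of a tentacle.
Theorems~\ref{th-main} and~\ref{th-inner} are proved in
Section~\ref{sec-results}. The Appendix computes the maximum of the planar
field.

\section{Notation and useful tools}\label{sec-tools}

\subsection{Notation}

The capacities $(\eta_x)_{x\in\Z^d}$ are independent exponential variables
of mean $1$, with law $P$ and expectation $E$. Under $\P_x$, $S$ is a
simple random walk from $x$, and the capacities are frozen. For a finite
$D\subset\Z^d$, let $\partial D$ be its outer boundary, and
\[
\tau_D=\min\{j\ge0:S(j)\notin D\},\qquad
G_D(x,y)=\E_x\sum_{j<\tau_D}\id_{\{S(j)=y\}}.
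\]
The function $G_D$ is symmetric and vanishes outside $D\times D$. With
$\Delta f(x)=\frac1{2d}\sum_{y\sim x}(f(y)-f(x))$, optional stopping gives,
for all $f$ and $x$,
\begin{equation}\label{dynkin}
f(x)=\E_xf(S(\tau_D))-\sum_yG_D(x,y)\Delta f(y).
\end{equation}

The volume of the unit ball of $\R^d$ is $v_d$, and $\id_y$ is the
indicator of $\{y\}$. Positive constants $c,C$ may change from line to
line, and $n$ is always large. A property holds \emph{eventually} if,
almost surely, it holds for all large $n$; its probability then tends
to~$1$. Events are \emph{negligible} if their probabilities are uniformly
$O(n^{-\gamma})$ for every $\gamma$. Given polynomially many negligible
events for each $n$, eventually none occurs.

\subsection{Some useful tools}

For $d\ge3$, let $G$ be Green's function of $\Z^d$ and $\Gamma=G(0,\cdot)$.
For $d=2$, let $-\Gamma$ be the potential kernel. Then
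$\Delta\Gamma=-\id_0$, and by Theorems 4.3.1 and 4.4.4 of \cite{LL} there
is a constant $\gamma_0$ such that
\begin{equation}\label{green}
\Gamma(x)=O(\|x\|^{-d})+
\begin{cases}
\frac{2}{(d-2)v_d}\|x\|^{2-d},&d\ge3,\\[2pt]
-\frac2\pi\log\|x\|-\gamma_0,&d=2.
\end{cases}
\end{equation}
By Taylor expansion, for a suitable constant $c_r$ the function
$q_r(x)=\|x\|^2+v_dr^d\,\Gamma(x)-c_r$ satisfies
\begin{equation}\label{parabola}
\Delta q_r=1-v_dr^d\id_0,\qquad
q_r(x)=d(r-\|x\|)^2+O(1)\quad\text{if }\big|r-\|x\|\big|\le r^{1/3}.
\end{equation}
Since $G_D(z,y)=\Gamma(y-z)-\E_y\Gamma(S(\tau_D)-z)$, we also get from
\eqref{green}, for $\eps\in(0,1)$ and $L$ large,
\begin{equation}\label{green-lower}
G_{\B(z,L)}(z,y)\ge c(\eps)L^{2-d}\quad\text{for }y\in\B(z,(1-\eps)L),
\end{equation}
and, when $d\ge3$,
\begin{equation}\label{green-diag}
G_{\B(z,L)}(z,z)\ge g-C/L,\qquad G(z,y)\le g-1\quad\text{for }y\ne z.
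\end{equation}
The last bound follows from $G(0,e_1)=g-1$ and the maximum principle.

\begin{lemma}\label{lem-exit}
For $x\in\B_R$ and $s\ge1$, we have
$\P_x(\tau_{\B(x,s)}\le\tau_{\B_R})\le2d(R+1-\|x\|)/s$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the smaller of the two times. Take a unit vector $\theta$
with $x\cdot\theta=\|x\|$, and let $Y_j=R+1-S(j)\cdot\theta$. The processes
$Y_j$, $Y_j^2-j/d$ and $\|S(j)-x\|^2-j$ are martingales, and
$0\le Y_\sigma\le Y_0+s+1$. Hence
$\E_x\|S(\sigma)-x\|^2=\E_x\sigma=d(\E_xY_\sigma^2-Y_0^2)\le dY_0(s+1)$.
Markov's inequality concludes.
\end{proof}

We use Bernstein's inequality in the following form (see
\cite[Theorem 2.8.2]{V}). If each $Y_y$ is a function of $\eta_y$ with
$0\le Y_y\le\eta_y$, and $(c_y)$ is deterministic with finite support, then
\begin{equation}\label{bernstein}
P\Big(\Big|\sum_yc_y(Y_y-EY_y)\Big|\ge a\Big)\le
2\exp\Big(-c\min\Big\{\frac{a^2}{\sum c_y^2},\frac a{\max|c_y|}\Big\}\Big).
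\end{equation}

\begin{lemma}\label{lem-trials}
Let $k\in\{d-1,d\}$. For each large $n$, let $\Sigma_n$ be a set of at
least $cn^{d-1}$ sites of $\B_{n+\ell^2}\setminus\B_{n-\ell^2}$. For
$z\in\Sigma_n$, let $\EE(n,z)$ be an event determined by the capacities in
$\B(z,\ell^5)$, of probability at least $n^{-k}e^{\ell/2}$. If $k=d-1$,
then $\bigcup_z\EE(n,z)$ holds eventually. If $k=d$, it almost surely holds
for infinitely many $n$.
\end{lemma}

\begin{proof}
A maximal $\ell^6$-separated subset of $\Sigma_n$ has at least
$cn^{d-1}\ell^{-6d}$ sites, and their events are independent. For $k=d-1$,
they all fail with probability at most $\exp(-c\ell^{-6d}e^{\ell/2})$,
which is summable in $n$. For $k=d$, use these subsets for all multiples
$n\in[N,2N]$ of $\lceil\ell(N)^6\rceil$. The events are still independent,
and the sum of their probabilities tends to infinity with $N$.
\end{proof}

\section{The filling process}\label{sec-filling}

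\subsection{Construction of the process}

Let $\nu_t(x)$ be the amount of fluid at $x$ at time $t$, and $A^*(t)$ the
set of full sites. They are defined by
\[
\nu_t(x)=\int_0^t\P_0\big(S(\tau_{A^*(s)})=x\big)\,ds,\qquad
A^*(t)=\{x:\nu_t(x)=\eta_x\}.
\]
Thus $A^*(0)=\emptyset$. Between two successive jump times
$0=T_0<T_1<\cdots$ of $A^*$, finitely many non-full sites receive fluid at
constant rates, which add up to $1$.

\begin{proposition}\label{prop-coupling}
The times $(T_N)_{N\ge1}$ form a Poisson process of rate $1$, and
$(A^*(T_N))_{N\ge0}$ has the law of internal DLA.
\end{proposition}

\begin{proof}
Condition on $(T_j,A^*(T_j))_{j\le N}$, which determines $\nu_{T_N}$.
Assume, as is true for $N=0$, that the residual capacities
$\eta_x-\nu_{T_N}(x)$, $x\notin A^*(T_N)$, are then independent
exponentials of mean $1$. Let $(p_x)$ be the exit distribution of
$A^*(T_N)$ from $0$. The times $(\eta_x-\nu_{T_N}(x))/p_x$ are independent
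exponentials of rates $p_x$. Their minimum $T_{N+1}-T_N$ is exponential of
rate $1$ and, independently of its value, it is attained at $x$ with
probability $p_x$. Given its value and location, the other residual
capacities at time $T_{N+1}$ are again independent exponentials of mean
$1$, by lack of memory. We conclude by induction.
\end{proof}

We write $A^*_n=A^*(v_dn^d)$. Omitting $n$ from the notation, we set
$\nu=\nu_{v_dn^d}$ and define the \emph{odometer}
\[
U(x)=\int_0^{v_dn^d}G_{A^*(s)}(0,x)\,ds .
\]
For any finite $D$ we have $\Delta G_D(0,\cdot)=\P_0(S(\tau_D)=\cdot)-\id_0$
on $\Z^d$. Hence $\Delta U=\nu-v_dn^d\id_0$, and \eqref{dynkin} reads
\begin{equation}\label{key}
U(x)=\E_xU(S(\tau_D))+v_dn^dG_D(x,0)-\sum_yG_D(x,y)\nu(y).
\end{equation}
This identity holds for each realization of the capacities, so $D$ may
depend on them. We always use it together with the following facts:
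\[
U\ge0,\qquad U=0\text{ outside }A_n^*,\qquad 0\le\nu\le\eta,\qquad
\nu=\eta\text{ on }A_n^*.
\]

\subsection{Coupling internal DLA and the filling process}\label{sec-reduction}

We realize internal DLA as $A(N)=A^*(T_N)$. Define $\delta_I^*(n)$ and
$\delta_O^*(n)$ by \eqref{errors}, with $A^*_n$ in place of $A(|\B_n|)$.
Almost surely $T_N=N+o(\sqrt{N\log N})$, and $|\B_n|=v_dn^d+O(n^{d-1})$.
Let $m_n=\lceil\sqrt{\log n}\rceil$ if $d=2$, and let $m_n$ be a large
integer constant if $d\ge3$. Then eventually
$A^*_{n-m}\subset A(|\B_n|)\subset A^*_{n+m}$ for all integers
$m\in[m_n,3m_n]$, so that
\begin{align*}
\delta_I^*(n+m)-m&\le\delta_I(n)\le\delta_I^*(n-m)+m,\\
\delta_O^*(n-m)-m&\le\delta_O(n)\le\delta_O^*(n+m)+m.
\end{align*}
Every large integer is of the form $n+m$, and also of the form $n-m$, with
$m\in[m_n,3m_n]$. It therefore suffices to prove Theorems~\ref{th-main}
and~\ref{th-inner} for $\delta_I^*$ and $\delta_O^*$.

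For the same reason, Theorem~\ref{th-known} holds for $\delta_I^*$ and
$\delta_O^*$. We fix $C_0\ge10$ such that, with $w=C_0\ell$, eventually
\begin{equation}\label{apriori}
\B_{n-w}\subset A_n^*\qquad\text{and}\qquad
A_n^*\cup\partial A_n^*\subset\B_{n+w}.
\end{equation}
From now on $R=n+w$, $B=\B_R$, and $\LL=B\setminus\B_{n-w}$.

\section{Estimates on the odometer}\label{sec-odometer}

\subsection{A comparison lemma}

The next lemma is deterministic. It says that if the potential of the noise
is nearly linear around $z$, then the odometer at $z$ is that of a ball
with a shifted radius.

\begin{lemma}\label{lem-compare}
Assume \eqref{apriori}. Let $\tilde\eta\le\eta$, and let
$\varphi:\Z^d\to\R$ satisfy $\Delta\varphi=\tilde\eta-1$ on $B$ and
$|\varphi|\le\ell^3$ on $\LL$. Let $z\in\LL$, $|X|\le w/2$ and $\xi\ge1$ be
such that
\[
\big|\varphi(x)-2dX(R-\|x\|)\big|\le\xi\qquad
\text{for all }x\in\LL\cap\B(z,\ell^4).
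\]
Then, with $C$ depending only on $d$ and $C_0$,
\[
-C\xi-\sum_yG_B(z,y)(\eta_y-\tilde\eta_y)\le U(z)-d(n+X-\|z\|)_+^2
\le C\xi-\sum_yG_{A_n^*}(z,y)(\eta_y-\tilde\eta_y).
\]
\end{lemma}

\begin{proof}
For $r\in[n,n+2w]$, let $\psi_r=q_r+\varphi+dX^2-2dX(R-r)$. By
\eqref{parabola}, we have $\Delta\psi_r=\tilde\eta-v_dr^d\id_0$ on $B$,
$|\psi_r|\le C\ell^3$ on $\LL$, and
\begin{equation}\label{psi}
\psi_r(x)=d(r+X-\|x\|)^2+O(\xi)\qquad\text{on }\LL\cap\B(z,\ell^4).
\end{equation}
Suppose $z\in D\subset B$ and $\partial D\subset\LL$. By
Lemma~\ref{lem-exit}, the event $S(\tau_D)\notin\B(z,\ell^4)$ has
$\P_z$-probability $O(\ell^{-3})$. It thus contributes $O(1)$ to
$\E_z\psi_r(S(\tau_D))$.

For the upper bound we may assume $z\in A_n^*$. Take $D=A_n^*$ and
$r=\max\{n,\|z\|-X\}$. As $r\ge n$, \eqref{key} and \eqref{dynkin} give
\[
U(z)+\sum_yG_D(z,y)(\eta_y-\tilde\eta_y)\le-\sum_yG_D(z,y)\Delta\psi_r(y)
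=\psi_r(z)-\E_z\psi_r(S(\tau_D)).
\]
By \eqref{psi}, $\psi_r(z)=d(n+X-\|z\|)_+^2+O(\xi)$, and the expectation is
at least $-C\xi$.

For the lower bound we may assume $\|z\|<n+X$. With $D=\B_{n+X}$, the same
two identities give
\[
U(z)+\sum_yG_D(z,y)(\eta_y-\tilde\eta_y)\ge\psi_n(z)-\E_z\psi_n(S(\tau_D)).
\]
By \eqref{psi} the expectation is now $O(\xi)$, and $G_D\le G_B$.
\end{proof}

\subsection{Dimension two}

Let $\ZZ_n$ consist of $n$ equally spaced points on the circle
$\{\|\zeta\|=n\}\subset\R^2$. For $\zeta\in\ZZ_n$, set
\begin{equation}\label{def-X}
\Pi(\zeta,y)=\frac{(n^2-\|y\|^2)_+}{2\pi n\|y-\zeta\|^2},\qquad
X(\zeta)=\sum_{y\notin\B(\zeta,\ell^6)}\Pi(\zeta,y)(1-\eta_y).
\end{equation}
The following statement concerns only sums of independent variables. It is
proved in the Appendix.

\begin{proposition}\label{prop-max}
Let $M_n$ be either $\max_{\ZZ_n}X$ or $\max_{\ZZ_n}(-X)$. Then
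$M_n/\log n\to1/\sqrt\pi$ in probability. Almost surely, its lower limit is
$1/\sqrt\pi$ and its upper limit is $\sqrt{2/\pi}$.
\end{proposition}

\begin{proposition}\label{prop-U2}
Let $d=2$. Eventually, for all $\zeta\in\ZZ_n$ and
$z\in\LL\cap\B(\zeta,\ell^4)$,
\[
\big|U(z)-2(n+X(\zeta)-\|z\|)_+^2\big|\le C\ell^{8/5}.
\]
\end{proposition}

\begin{proof}
We use the method of images. For $y\in B\setminus\{0\}$, let
$y'=R^2y/\|y\|^2$, and choose a site $y^*\notin B$ with $\|y^*-y'\|\le2$.
Define
\[
\tilde G(x,y)=\Gamma(x-y)-\Gamma(x-y^*)+\frac2\pi\log\frac{\|y\|}R,\qquad
\tilde G(x,0)=\Gamma(x)+\frac2\pi\log R+\gamma_0 .
\]
Then $\varphi(x)=\sum_{y\in B}\tilde G(x,y)(1-\eta_y)$ satisfies
$\Delta\varphi=\eta-1$ on $B$.

Let $x\in\LL$ and $y\in B$, with $\|x-y\|\ge4$. Put
\[
Z=\frac{(R^2-\|x\|^2)(R^2-\|y\|^2)}{R^2\|x-y\|^2}.
\]
For $y\ne0$ we have $\|y\|^2\|x-y'\|^2=R^2\|x-y\|^2(1+Z)$, and in
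particular $\|x-y'\|\ge\|x-y\|$. So \eqref{green} gives, also for $y=0$,
\begin{equation}\label{image}
\tilde G(x,y)=\frac1\pi\log(1+Z)+O(\|x-y\|^{-1}).
\end{equation}
Since $R-\|x\|\le2w$ and $R-\|y\|\le2w+\|x-y\|$, we have
$1+Z\le(1+4w/\|x-y\|)^2$. If instead $\|x-y\|<4$, then $\|x-y^*\|\le Cw$.
Therefore, for all $x\in\LL$ and $y\in B$,
\begin{equation}\label{image-bound}
|\tilde G(x,y)|\le C\min\Big\{\log\ell,\ \frac{\ell}{1+\|x-y\|}\Big\}.
\end{equation}
Thus $\sum_y\tilde G(x,y)^2\le C\ell^3$, and $\{|\varphi(x)|>\ell^3\}$ is
negligible by \eqref{bernstein}.

Now let $x\in\LL\cap\B(\zeta,2\ell^4)$, and let $y\in B$ with
$s=\|y-\zeta\|\ge\ell^6$. Then $Z=O(\ell/s)$, and
\begin{gather*}
\frac{R^2-\|x\|^2}{R^2}=\frac{2(R-\|x\|)}n\big(1+O(\ell/n)\big),\qquad
R^2-\|y\|^2=(n^2-\|y\|^2)_++O(n\ell),\\
\|x-y\|^{-2}=s^{-2}\big(1+O(\ell^4/s)\big).
\end{gather*}
Hence $\frac1\pi\log(1+Z)=4(R-\|x\|)\Pi(\zeta,y)+O(\ell^5/s^2)$, and by
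\eqref{image},
\[
\tilde G(x,y)=4(R-\|x\|)\Pi(\zeta,y)+O(1/s).
\]
Using \eqref{image-bound} for $y\in\B(\zeta,\ell^6)$, we obtain
\[
\varphi(x)-4(R-\|x\|)X(\zeta)=\sum_yc_y(1-\eta_y),\qquad
\sum_yc_y^2\le C\ell^2\log\ell,\quad\max_y|c_y|\le C\log\ell .
\]
By \eqref{bernstein}, this exceeds $\ell^{8/5}$ in absolute value with
probability at most $2\exp(-c\ell^{6/5}/\log\ell)$, which is negligible.
Finally, eventually $\max_{\ZZ_n}|X|\le\ell\le w/2$, by
Proposition~\ref{prop-max}. We apply Lemma~\ref{lem-compare} with
$\tilde\eta=\eta$, $X=X(\zeta)$ and $\xi=\ell^{8/5}$.
\end{proof}

\subsection{Dimension three or more}

Here $\log n=\ell^2$. Let $x\in\LL$. By \eqref{green}, and by
Lemma~\ref{lem-exit} with $s=\|x-y\|/2$ and the strong Markov property,
\begin{equation}\label{GB}
G_B(x,y)\le\frac{C}{(1+\|x-y\|)^{d-2}}\min\Big\{1,\frac\ell{1+\|x-y\|}\Big\}.
\end{equation}
It follows that
\begin{equation}\label{sums}
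\sum_yG_B(x,y)^2\le C\ell,\qquad
\sum_{y\notin\B(x,\ell^4)}G_B(x,y)^2\le\frac C{\ell^2},\qquad
\sum_{\|y\|\ge n-\ell^2}G_B(x,y)\le C\ell^5 .
\end{equation}
For the last sum, note that $B\setminus\B_{n-\ell^2}$ has at most
$C\ell^22^{j(d-1)}$ sites in $\B(x,2^j)$, and sum over $j\le C\log n$.

Call $z\in\LL$ \emph{quiet} if $\eta_y\le\sqrt\ell$ for all
$y\in\B(z,3\ell^4)\setminus\{z\}$, and
\[
\Big|\sum_{y\in\B(x,\ell^4)\setminus\{z\}}G_B(x,y)(1-\eta_y)\Big|\le\ell
\qquad\text{for all }x\in\LL\cap\B(z,2\ell^4).
\]
This event depends only on the capacities in
$\B(z,3\ell^4)\setminus\{z\}$. By \eqref{bernstein} and \eqref{sums}, it
fails with probability at most $C\ell^{4d}(e^{-\sqrt\ell}+e^{-c\ell})$,
which tends to $0$.

\begin{proposition}\label{prop-U3}
Let $d\ge3$. Eventually, the following hold for all $z\in\LL$.
\begin{itemize}
\item[(a)] $U(z)\le d(n-\|z\|)_+^2+C\ell^{8/5}$.
\item[(b)] If $\eta\le\sqrt\ell$ on $\B(z,\ell^4)$, then
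$U(z)\ge d(n-\|z\|)_+^2-C\ell^{8/5}$.
\item[(c)] If $z$ is quiet, then for all $x\in\LL\cap\B(z,\ell)$,
\[
-C\ell-G(x,z)\eta_z\le U(x)-d(n-\|x\|)_+^2\le C\ell-G_{A_n^*}(x,z)\eta_z .
\]
\end{itemize}
\end{proposition}

\begin{proof}
Let $\tilde\eta_y=\min\{\eta_y,\sqrt\ell\}$ if $\|y\|\ge n-\ell^2$, and
$\tilde\eta_y=\eta_y$ otherwise. Let
$\varphi(x)=\sum_yG_B(x,y)(1-\tilde\eta_y)$, so that
$\Delta\varphi=\tilde\eta-1$ on $B$. We claim that eventually, for all
$x\in\LL$, we have $|\varphi(x)|\le\ell^{8/5}$ and
\begin{equation}\label{far}
\Big|\sum_{y\notin\B(x,\ell^4)}G_B(x,y)(1-\tilde\eta_y)\Big|\le\ell,\qquad
\sum_{y\notin\B(x,\ell^4)}G_B(x,y)(\eta_y-\tilde\eta_y)\le\ell .
\end{equation}
By \eqref{sums}, these three sums, and all their subsums, have mean
$O(\ell^5e^{-\sqrt\ell})$. By \eqref{bernstein}, \eqref{GB} and
\eqref{sums}, the bounds \eqref{far} fail with probability
$O(e^{-c\ell^4})$. In $\varphi(x)$, the sites of $\B(x,\sqrt\ell)$
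contribute at most $C\ell^{3/2}$, because of the truncation. The other
coefficients are at most $C\ell^{-1/2}$. So the remaining sum exceeds
$\ell^{8/5}/2$ in absolute value with probability at most
$2\exp(-c\ell^{21/10})$. All these events are negligible, and the claim
follows.

Lemma~\ref{lem-compare} with $X=0$ and $\xi=\ell^{8/5}$ gives (a) and,
with the second bound in \eqref{far}, also (b). If $z$ is quiet, the first
bound in \eqref{far} and $\tilde\eta_z\le\sqrt\ell$ show that
$|\varphi|\le3\ell$ on $\LL\cap\B(z,2\ell^4)$. Apply
Lemma~\ref{lem-compare} at $x$, with $X=0$ and $\xi=3\ell$. In
$\B(x,\ell^4)$ the function $\eta-\tilde\eta$ vanishes except at $z$, where
it lies in $[\eta_z-\sqrt\ell,\eta_z]$. With \eqref{far}, this gives (c).
\end{proof}

\section{Estimates on tentacles}\label{sec-tentacles}

\subsection{Chains of bridges}

The integral in \eqref{def-I} solves the following optimization problem.
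Fix $\theta$, and let $I(\theta)=\int_0^\infty f_\theta^{-2}$. A
\emph{chain} is a finite sequence of bridges with parameters
$(m_i,\kappa_i,\rho_i)_{i\le p}$, where all $\rho_i>0$. Its height is
$\sum_i\rho_i$, and its \emph{energy} is
$\sum_im_i(\kappa_1+\dots+\kappa_i)$.

\begin{lemma}\label{lem-chain}
\begin{itemize}
\item[(a)] A chain of height $L$ has energy at least $L^2/(2I(\theta))$.
\item[(b)] Let $0<I'<I(\theta)$. For $L\to\infty$, there are chains of
$O(L)$ bridges, taken from a fixed finite family, with height $L+O(1)$ and
energy at most $L^2/(2I')+O(L)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $K_i=\sum_{j\le i}\kappa_j$, $M_i=\sum_{j>i}m_j$ and
$\lambda_i=K_i/M_i$, so that $0=\lambda_0<\dots<\lambda_p=\infty$. Let
$F_i=m_iK_i+\kappa_iM_i=m_iK_{i-1}+\kappa_iM_{i-1}$. Then
\[
\int_{\lambda_{i-1}}^{\lambda_i}\frac{d\lambda}{f_\theta(\lambda)^2}
\ge\int_{\lambda_{i-1}}^{\lambda_i}
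\frac{\rho_i^2\,d\lambda}{(\lambda m_i+\kappa_i)^2}
=\frac{\rho_i^2}{m_i}\cdot\frac{M_{i-1}-M_i}{F_i}=\frac{\rho_i^2}{F_i}.
\]
By the Cauchy--Schwarz inequality, $L^2\le I(\theta)\sum_iF_i$. Finally,
$\sum_iF_i=\sum_im_i(K_i+K_{i-1})$ is at most twice the energy.

(b) There are countably many bridges. By monotone convergence, there is a
minimum $f$ of finitely many functions $(\lambda m+\kappa)/\rho$ such that
$J=\int_0^\infty f^{-2}\in[I',\infty)$. Take
$0=\lambda_0<\dots<\lambda_p=\infty$ such that
$f(\lambda)=(\lambda m_i+\kappa_i)/\rho_i$ on $(\lambda_{i-1},\lambda_i)$.
This time, define $(K_i,M_i)=(\lambda_i,1)/f(\lambda_i)$ for $i<p$, and
$(K_p,M_p)=(\rho_p/m_p,0)$. Both $(K_{i-1},M_{i-1})$ and $(K_i,M_i)$ lie on
the line $m_iK+\kappa_iM=\rho_i$, and $f$ is increasing. So there is
$\alpha_i>0$ with
\[
M_{i-1}-M_i=\alpha_im_i,\qquad K_i-K_{i-1}=\alpha_i\kappa_i .
\]
The integral of $f^{-2}$ over $(\lambda_{i-1},\lambda_i)$ is
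$(\rho_i/m_i)(M_{i-1}-M_i)=\alpha_i\rho_i$. Since $K_0=M_p=0$,
\[
J=\sum_i\alpha_i\rho_i=\sum_i\alpha_i(m_iK_i+\kappa_iM_i)
=\sum_i\alpha_im_i(K_i+K_{i-1}).
\]
Take $\lfloor\alpha_iL/J\rfloor$ copies of the $i$-th bridge, for
$i=1,\dots,p$ in this order. The height is $L+O(1)$. The energy is
\[
\frac{L^2}{J^2}\sum_i\alpha_im_i\frac{K_{i-1}+K_i}2+O(L)
=\frac{L^2}{2J}+O(L).\qedhere
\]
\end{proof}

\subsection{The cost of a tentacle}

\begin{proposition}\label{prop-tentacle}
For $\|z\|>L$, let $\mathcal T(z,L)$ be the event that $z\in A_n^*$ and
$U\le L^{5/3}$ on $\B(z,L+1)$. As $L\to\infty$, uniformly in $n$ and $z$,
\[
P(\mathcal T(z,L))\le
\begin{cases}
\exp(-L^{16/15}),&d=2,\\
\exp\big(-(1-o(1))L^2/(2I_d)\big),&d\ge3.
\end{cases}
\]
\end{proposition}

\begin{proof}
Fix $\eps\in(0,1/8]$; constants may depend on it. Let
\[
Q=\B(z,(1-\eps)L),\qquad s=\lceil L^{1/(7d)}\rceil,\qquad
W=\sum_{y\in Q}\log(1/\eta_y)\,\id_{\{\eta_y\le e^{-s}\}}.
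\]
For large $L$ we have
$Ee^{(1-\eps)W}\le(1+e^{-\eps s}/\eps)^{|Q|}\le2$, whence
\begin{equation}\label{W}
P(W\ge a)\le2e^{-(1-\eps)a}.
\end{equation}
We work on $\mathcal T(z,L)$, set $D=A_n^*\cap Q$, and show that $W$ is
large.

\medskip\noindent{\bf Step 1: the set $D$ is sparse.}
Apply \eqref{key} at $z$ in the domain $\B(z,L)$. With
\eqref{green-lower}, it gives $\sum_{y\in D}\eta_y\le CL^{d-1/3}$. So at
most $CL^{d-1/6}$ sites of $D$ have $\eta_y>L^{-1/6}$. The number of sites
of $Q$ with $\eta_y\le L^{-1/6}$ is binomial with mean $O(L^{d-1/6})$.
Hence, outside an event of probability at most $\exp(-L^{d-1/6})$, we have
$|D|\le CL^{d-1/6}$. This probability is much smaller than the claimed
bounds, and we assume $|D|\le CL^{d-1/6}$ from now on.

A sparse set is hard to cross (a finer statement is in \cite{AG2}). Indeed,
Doob's inequality and the bound $\P_x(S(j)=y)\le Cj^{-d/2}$ give
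\[
\P_x(\tau_{\B(x,b)}<\tau_D)\le j/b^2+C|D|j^{-d/2}\qquad\text{for all }j\ge1.
\]
This is at most $1/2$ if $b$ is a large multiple of $L^{1-1/(6d)}$ and
$j=\lfloor b^2/4\rfloor$. By iteration, for all $x$,
\begin{equation}\label{cross}
\P_x(\tau_{\B(x,\eps L/2)}<\tau_D)\le\exp(-cL^{1/(6d)})\le e^{-3s}.
\end{equation}

\noindent{\bf Step 2: the capacities are small.}
Let $h(y)=\P_y(S\text{ visits $z$ before }\tau_D)=G_D(z,y)/G_D(z,z)$. This
function is harmonic on $D\setminus\{z\}$, is maximal at $z$, and vanishes
outside $D$. Let $x_*$ maximize $h$ outside $\B(z,(1-\eps)L-1)$. Since
$U=0$ on $Q\setminus D$, \eqref{key} gives
\[
\sum_yG_D(z,y)\eta_y\le L^{5/3}\,\P_z(S(\tau_D)\notin Q)
\le L^{5/3}|Q|\,G_D(z,x_*),
\]
where we decomposed according to the last site visited in $D$. Thus
$h(y)\eta_y\le L^{d+2}h(x_*)$ for all $y$. In particular $h(x_*)>0$.

Stop a walk from $x_*$ when it enters $\B(z,(1-2\eps)L)$. By
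\eqref{cross}, there is a site $x_0$ with
\[
\|x_0-z\|\ge(1-2\eps)L-1\qquad\text{and}\qquad h(x_*)\le e^{-3s}h(x_0).
\]
Let $u=\log(h/h(x_0))$, with $\log0=-\infty$. As $L^{d+2}\le e^s$, we get
$\eta_y\le e^{-u(y)-2s}$, and so
\begin{equation}\label{W-lower}
W\ge\sum_{y:\,u(y)\ge-1}(u(y)+2s).
\end{equation}

\noindent{\bf Step 3: the case $d=2$.}
By the maximum principle, the connected component of $x_0$ in $\{u\ge0\}$
contains $z$. It thus has at least $L/2$ sites, and
$W\ge sL\ge L^{15/14}$. We conclude by \eqref{W}.

\medskip\noindent{\bf Step 4: the case $d\ge3$.}
We cut $D$ into bridges along level sets of $u$. For $j\in\{1,\dots,s\}$,
let $a_0=0$ and, for $i\ge1$,
\[
a_i=j+(i-1)s,\qquad D_i=\{y\ne z:\ a_{i-1}-1\le u(y)<a_i\}.
\]
On $D_i$ we have $u\ge-1$ and $u+2s\ge is$. A site $y$ lies in at most two
of the $D_i$, and in two only if $\lfloor u(y)\rfloor\equiv j-1\pmod s$.
Choose $j$ such that this residue class carries at most a fraction $1/s$ of
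the sum in \eqref{W-lower}. Then
\begin{equation}\label{energy}
\sum_{i\ge1}is|D_i|\le(1+1/s)W.
\end{equation}

Starting from $x_0$, we construct sites $x_i$ such that $x_i=z$ or
$u(x_i)\ge a_i$. If $x_{i-1}\notin D_i$, take $x_i=x_{i-1}$. Otherwise
$h(x_{i-1})=\E_{x_{i-1}}h(S(\tau_{D_i}))$. The exit sites with
$u<a_{i-1}-1$ contribute at most $h(x_{i-1})/e$ to this expectation. Any
other exit site $x$ lies in $Q$, and satisfies $x=z$ or $u(x)\ge a_i$. It
has a neighbor $y\in D_i$, at which $h$ is harmonic, so
$h(x)\le2d\,h(y)\le2d\,e^sh(x_{i-1})$. Hence one of these sites, which we
call $x_i$, satisfies
\[
\P_{x_{i-1}}(S(\tau_{D_i})=x_i)\ge\frac{1-1/e}{2d\,e^s|Q|}
\ge e^{-(1+\eps)s}.
\]
In this case $(D_i-x_{i-1},\,x_i-x_{i-1})$ is a bridge of cost at most
$(1+\eps)s$.

Since $u$ is bounded above, $x_i=z$ for large $i$. Let
$\theta=(z-x_0)/\|z-x_0\|$, and keep only the bridges with positive height
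along $\theta$. They form a chain of height at least $\|z-x_0\|$ and energy
at most $(1+\eps)\sum_iis|D_i|$. By Lemma~\ref{lem-chain}(a) and
\eqref{energy},
\[
(1+\eps)(1+1/s)\,W\ge\frac{((1-2\eps)L-1)^2}{2I_d}.
\]
We conclude by \eqref{W}, since $\eps$ is arbitrary.
\end{proof}

\section{The filling process fluctuations}\label{sec-results}

We now prove Theorems~\ref{th-main} and~\ref{th-inner} for $\delta_I^*$ and
$\delta_O^*$, which suffices by Section~\ref{sec-reduction}.

\subsection{The planar cluster}

Let $d=2$ and $\eps\in(0,1)$, and put $L=\eps\ell/2$. By
Proposition~\ref{prop-tentacle}, the events $\mathcal T(z,L)$, $z\in\LL$,
are negligible. So eventually none of them occurs, \eqref{apriori} and the
conclusion of Proposition~\ref{prop-U2} hold, and
$\max_{\ZZ_n}|X|\le\ell$. Let $\zeta\in\ZZ_n$ and
$z\in\LL\cap\B(\zeta,\ell^2)$.
\begin{itemize}
\item If $\|z\|\le n+X(\zeta)-\eps\ell$, then $U(z)>0$, so $z\in A_n^*$.
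\item If $\|z\|\ge n+X(\zeta)+\eps\ell$, then $U\le C\ell^{8/5}\le L^{5/3}$
on $\B(z,L+1)$; recall that $U=0$ outside $B$. As $\mathcal T(z,L)$ fails,
$z\notin A_n^*$.
\end{itemize}
The balls $\B(\zeta,\ell^2)$ cover $\LL$, and every point of the ray
through $\zeta$ is within distance $1$ of a site. Therefore, eventually,
\[
\Big|\delta_O^*(n)-\max_{\ZZ_n}X\Big|\le\eps\ell+2,\qquad
\Big|\delta_I^*(n)-\max_{\ZZ_n}(-X)\Big|\le\eps\ell+2.
\]
Theorem~\ref{th-main} for $d=2$ now follows from
Proposition~\ref{prop-max}.

\subsection{The inner ball}

Let $d\ge3$ and $k\in\{d-1,d\}$. Put $L_k=\sqrt{kg/d}\;\ell$, and let $C_1$
be a large constant. The constants $C$ below do not depend on $C_1$.

\paragraph{Upper bound.}
Let $z\in\LL\cap\B_n$, $L=n-\|z\|$ and $D=\B_n$. By \eqref{dynkin} and
\eqref{parabola},
\[
v_dn^dG_D(z,0)-\sum_yG_D(z,y)=q_n(z)-\E_zq_n(S(\tau_D))=dL^2+O(1).
\]
If $z\notin A_n^*$, then $U(z)=0$, and \eqref{key} yields
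\[
g\eta_z\ge dL^2-C-Y,\qquad\text{where}\quad
Y=\sum_{y\ne z}G_D(z,y)(\eta_y-1).
\]
For $0\le t\le1-1/g$ we have
$Ee^{t(\eta_y-1)}=e^{-t}/(1-t)\le e^{Ct^2}$. So $Ee^{Y/g}\le e^{C\ell}$, by
\eqref{green-diag} and \eqref{sums}. Since $\eta_z$ is independent of $Y$,
\[
P(z\notin A_n^*)\le\exp(-dL^2/g+C\ell).
\]
If $C_1$ is large and $L\ge L_k+C_1$, this is at most $n^{-k}e^{-2\ell}$.
As $|\LL|\le C\ell n^{d-1}$,
\[
P\big(\text{\eqref{apriori} holds and }\delta_I^*(n)\ge L_k+C_1\big)
\le n^{d-1-k}e^{-\ell}.
\]
This tends to $0$ for $k=d-1$, and is summable for $k=d$. Hence
$P(\delta_I^*(n)<L_{d-1}+C_1)\to1$, and eventually
$\delta_I^*(n)<L_d+C_1$.

\paragraph{Lower bound.}
Let $\Sigma_n=\{z:L_k-C_1-1\le n-\|z\|\le L_k-C_1\}$. Let $\EE(n,z)$ be the
event that $z$ is quiet and $k\ell^2-\ell\le\eta_z\le k\ell^2$. Its
probability is $(1-o(1))n^{-k}e^\ell$, so Lemma~\ref{lem-trials} applies.

We claim that eventually $\EE(n,z)$ forces $z\notin A_n^*$. On this event,
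Proposition~\ref{prop-U3}(c) and \eqref{green-diag} give, for
$x\in\B(z,\eps\ell)\setminus\{z\}$,
\[
U(x)\ge d(L_k-C_1-1-\eps\ell)^2-(g-1)k\ell^2-C\ell .
\]
Since $dL_k^2=gk\ell^2$, this is positive for a small $\eps=\eps(d)$ and
large $n$. If $z\in A_n^*$, we thus have $\B(z,\eps\ell)\subset A_n^*$.
Then \eqref{green-diag} and the upper bound in
Proposition~\ref{prop-U3}(c) give
\[
0\le U(z)\le d(L_k-C_1)^2+C\ell-(g-C/\ell)(k\ell^2-\ell)
\le-2dC_1L_k+dC_1^2+C\ell .
\]
This is impossible if $C_1$, and then $n$, are large. The claim follows.

Consequently $\delta_I^*(n)\ge L_{d-1}-C_1-1$ eventually, and almost surely
$\delta_I^*(n)\ge L_d-C_1-1$ infinitely often. Also, events whose
probabilities tend to $1$ almost surely occur infinitely often, which
bounds the lower limit from above. This proves Theorem~\ref{th-inner}, and
with it Theorem~\ref{th-main} for $\delta_I$.

\subsection{The outer ball}

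Again $d\ge3$ and $k\in\{d-1,d\}$.

\paragraph{Lower bound.}
Let $b>0$ with $b^2<2kI_d$. Choose $\theta$ and $I'<I(\theta)$ with
$b^2<2kI'$. Lemma~\ref{lem-chain}(b) provides a chain $(D_i,x_i)_{i\le p}$,
with $p=O(\ell)$ and height $b\ell+O(1)$, such that
\[
\sum_i|D_i|K_i\le\frac{b^2}{2I'}\log n+O(\ell),\qquad
K_i=\kappa_1+\dots+\kappa_i .
\]
For $\eps\in(0,1)$, let $\Sigma_n$ be the set of sites $z$ with
$\eps\ell\le n-\|z\|\le2\eps\ell$ and
$\big\|z/\|z\|-\theta\big\|\le\eps$. For such $z$, put
$z_i=z+x_1+\dots+x_i$. By symmetry, a walk from $z_i$ exits the reflected
set $z_i-D_i$ at $z_{i-1}$ with probability $e^{-\kappa_i}$. Let $\EE(n,z)$
be the event
\[
\eta\le\sqrt\ell\ \text{ on }\B(z,\ell^4),\qquad
\eta\le\ell^{-2}e^{-K_i}\ \text{ on }z_i-D_i\ \text{ for each }i\le p .
\]
We have $P(\eta_y\le t)\ge t/2$ for $t\in(0,1]$. So, whether or not the
sets $z_i-D_i$ overlap,
\[
P(\EE(n,z))\ge\frac12\prod_{i\le p}
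\Big(\frac{e^{-K_i}}{2\ell^2}\Big)^{|D_i|}
\ge n^{-b^2/(2I')-o(1)},
\]
and Lemma~\ref{lem-trials} applies.

Eventually, on $\EE(n,z)$, Proposition~\ref{prop-U3}(b) gives
$U(z_0)\ge1$. Apply \eqref{key} at $z_i$ in the domain $z_i-D_i$. The
bridges come from a finite family, so
\[
U(z_i)\ge e^{-\kappa_i}U(z_{i-1})-C\ell^{-2}e^{-K_i}.
\]
Hence $e^{K_p}U(z_p)\ge1-Cp\ell^{-2}>0$, and $z_p\in A_n^*$. Projecting on
$z/\|z\|$, we get $\|z_p\|\ge n+(b-C\eps)\ell$, with $C$ independent of
$\eps$. Since $\eps$ and $b$ are arbitrary, almost surely
\[
\liminf_n\delta_O^*(n)/\ell\ge\sqrt{2(d-1)I_d},\qquad
\limsup_n\delta_O^*(n)/\ell\ge\sqrt{2dI_d}.
\]
This argument did not assume that $I_d$ is finite. Together with
\eqref{apriori}, it shows that $I_d<\infty$.

\paragraph{Upper bound.}
Let $b>0$ with $b^2>2kI_d$, and $L=b\ell$. Suppose that \eqref{apriori} and
Proposition~\ref{prop-U3}(a) hold, as they eventually do. If
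$\delta_O^*(n)\ge L+1$, there is $z\in A_n^*\cap\LL$ such that $\B(z,L+1)$
does not meet $\B_n$. On this ball $U\le C\ell^{8/5}\le L^{5/3}$, so
$\mathcal T(z,L)$ occurs. By Proposition~\ref{prop-tentacle},
\[
P\Big(\bigcup_{z\in\LL}\mathcal T(z,L)\Big)\le n^{d-1-b^2/(2I_d)+o(1)}.
\]
For $k=d$ this is summable, which bounds the upper limit. For $k=d-1$ it
tends to $0$, which gives the convergence in probability and bounds the
lower limit. The proof of Theorem~\ref{th-main} is complete.\qed

\appendix
\section{The maximum of the planar field}

We prove Proposition~\ref{prop-max} for $X$; the proof for $-X$ is
identical. The lower bound is an instance of the multiscale second moment
method for log-correlated fields, see \cite{BDG,K}.

\medskip\noindent{\bf Step 1: exponential moments.}
Let $\zeta\in\ZZ_n$ and $s=\|y-\zeta\|$, and let $\alpha$ be the angle
between $y-\zeta$ and $-\zeta$. Then
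$\Pi(\zeta,y)=\big(\frac{\cos\alpha}{\pi s}-\frac1{2\pi n}\big)_+$, so that
$\Pi(\zeta,y)^2=(\cos\alpha)_+^2/(\pi s)^2+O(1/(ns))$. Comparing with an
integral, we get for $2\le a\le a'\le3n$
\begin{equation}\label{variance}
\sum_{a\le\|y-\zeta\|<a'}\Pi(\zeta,y)^2=\frac1{2\pi}\log\frac{a'}a+O(1).
\end{equation}
The coefficients in \eqref{def-X} are at most $\ell^{-6}$, and
$\log Ee^{t(1-\eta_y)}=t^2/2+O(|t|^3)$ for small $t$. So for fixed
$\lambda\in\R$, uniformly over all $\zeta$ and all subsums $Y$ of
$X(\zeta)$,
\begin{equation}\label{mgf}
\log Ee^{\lambda Y}=(1+o(1))\frac{\lambda^2}2\operatorname{Var}Y .
\end{equation}
Taking $\lambda=2\pi b$ gives $P(X(\zeta)\ge b\log n)\le n^{-\pi b^2+o(1)}$
for $b>0$. Hence $P(M_n\ge b\log n)$ tends to $0$ if $\pi b^2>1$, and is
summable if $\pi b^2>2$. This gives all the upper bounds.

\medskip\noindent{\bf Step 2: a second moment estimate.}
Let $k\in\{1,2\}$, and let $b>0$ with $\pi b^2<k$. Put $\ZZ=\ZZ_N$ if
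$k=1$, and $\ZZ=\bigcup_{N\le n\le2N}\ZZ_n$ if $k=2$. For $1\le s\le N$, a
disc of radius $s$ centered in $\ZZ$ contains between $cs^k$ and $Cs^k$
points of $\ZZ$. It remains to show that, for each $\eps>0$, almost surely
$\max_\ZZ X\ge(b-2\eps)\log N$ for all large $N$.

Fix a large integer $K$, and let $J=K-6$ and $s_j=N^{j/K}$. For
$2\le j\le J$, let $X_j(\zeta)$ be the part of $X(\zeta)$ coming from the
sites with $s_{j-1}\le\|y-\zeta\|<s_j$. By \eqref{variance} and
\eqref{mgf}, $\log Ee^{\lambda X_j(\zeta)}/\log N\to\lambda^2/(4\pi K)$ for
all $\lambda$. The G\"artner--Ellis theorem then gives, uniformly in
$\zeta\in\ZZ$,
\[
P\Big(X_j(\zeta)\ge\frac bK\log N\Big)=pN^{o(1)},\qquad p=N^{-\pi b^2/K}.
\]
Call $\zeta$ \emph{good} if these $J-1$ independent events all occur. A
\emph{patch} is the intersection $\mathcal P$ of $\ZZ$ with a disc of
radius $s_J$ centered in $\ZZ$. The number $Y$ of its good points has mean
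$|\mathcal P|p^{J-1}N^{o(1)}$.

For $\zeta,\zeta'\in\mathcal P$, let $i\in\{1,\dots,J+1\}$ be minimal with
$\|\zeta-\zeta'\|<s_i$. The variables $X_j(\zeta')$ with $2\le j\le i-2$
involve only sites with $s_{i-2}\le\|y-\zeta\|<s_{i+1}$. They are therefore
independent of the $X_j(\zeta)$ with $j\notin\{i-1,i,i+1\}$. So both points
are good with probability at most $p^{(J-4)+(i-3)}N^{o(1)}$. Since
$s_i^kp^i$ increases with $i$,
\[
EY^2\le|\mathcal P|\sum_{i=1}^{J+1}s_i^k\,p^{J+i-7}N^{o(1)}
\le|\mathcal P|\,s_{J+1}^k\,p^{2J-6}N^{o(1)}.
\]
It follows that
\[
P(Y>0)\ge\frac{(EY)^2}{EY^2}\ge N^{-k/K}p^4N^{o(1)}\ge N^{-5k/K+o(1)}.
\]

\noindent{\bf Step 3: conclusion.}
There are at least $c(N/s_J)^k=cN^{6k/K}$ patches whose centers are $5s_J$
apart, and they involve disjoint sets of capacities. So the probability
that $\ZZ$ has no good point is at most $\exp(-N^{k/K+o(1)})$, which is
summable.

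By \eqref{variance}, the remainder $X(\zeta)-\sum_{j=2}^JX_j(\zeta)$ has
variance at most $\frac7{2\pi K}\log N+O(1)$. By \eqref{mgf}, it is below
$-\eps\log N$ with probability at most $N^{-\pi\eps^2K/7+o(1)}$. For large
$K$ this is at most $N^{-4}$, while $|\ZZ|\le CN^2$. By the Borel--Cantelli
lemma, almost surely, for all large $N$,
\[
\max_\ZZ X\ge\Big(\frac{K-7}K\,b-\eps\Big)\log N\ge(b-2\eps)\log N,
\]
provided $K$ is large enough.\qed

\end{document}
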